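\documentclass[reqno]{amsart}

\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}

\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PGO}{\mathrm{PGO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Sim}{\mathrm{Sim}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\cohom}{\mathrm{H}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\integers}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Khat}{\widehat{K}}
\newcommand{\longto}{\longrightarrow}

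\begin{document}

\title[The Kneser--Tits problem for $E_8$]{Some groups of type $E_8$ have nontrivial Whitehead group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20G15, 20G41, 14E08, 11E72}

\keywords{Kneser--Tits problem, exceptional group, $R$-equivalence, rationality}


\begin{abstract}
Let $G$ be an isotropic algebraic group of type $E_8$ over a field $K$. The Kneser--Tits problem asks whether the Whitehead group $W(K,G)$ is trivial, or equivalently whether the abstract group $G(K)$ is simple. This is known if $G$ has $K$-rank at least two. We prove that it fails for both Tits indices of rank one: over suitable finitely generated extensions of any algebraically closed field of characteristic zero, $W(K,G)$ has arbitrarily large elementary abelian $2$-groups as quotients. Consequently, a group of type $E_8$ need not be rational as a variety, nor even retract rational.
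\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected, absolutely almost simple, isotropic algebraic group over an infinite field $K$. The $K$-points of the unipotent radicals of its parabolic $K$-subgroups generate a normal subgroup $G(K)^+$ of $G(K)$. Tits showed that $G(K)^+$ is simple modulo its centre \cite{Ti1}. The Kneser--Tits problem, which dates from the sixties, asks whether the Whitehead group
\[
  W(K,G) := G(K)/G(K)^+
\]
is trivial. Platonov found counterexamples of type $A_n$ \cite{Pl}. Since then, the question has been for which Tits indices the answer is positive; see Gille's survey \cite{Gi3}.

The problem is closely tied to rationality, because $W(K,G)$ is trivial whenever the variety $G$ is rational. Chernousov and Platonov proved rationality for many indices \cite{CP}. On the other hand, Merkurjev computed the $R$-equivalence classes in classical adjoint groups, and obtained non-rational groups of type $D_n$ in this way \cite{Me1}. Gille constructed such groups of type $D_4$ out of triquadratic field extensions \cite{Gi1}.

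This paper deals with type $E_8$, where there are six isotropic indices. The Whitehead group is trivial for the four indices of rank at least two. This is classical for the split group and for $E_{8,4}^{28}$. It is due to Parimala, Tignol and Weiss for $E_{8,2}^{66}$ \cite{PTW}, and to Alsaody, Chernousov and Pianzola \cite{ACP} and Thakur \cite{Th} for $E_{8,2}^{78}$. There remain the two indices $E_{8,1}^{91}$ and $E_{8,1}^{133}$ of rank one, whose anisotropic kernels have type $D_7$ and $E_7$. To our knowledge, both were open, and neither a nontrivial Whitehead group of exceptional type nor a non-rational group of type $E_8$ was known.

We show in Theorem \ref{main} that the Kneser--Tits problem has a negative answer for each of these two indices. More precisely, $W(K,G)$ can have $(\integers/2)^n$ as a quotient for any given $n$, so that $G(K)$ is not even perfect. It follows that these groups are not retract rational, and that the generic group of type $E_8$, which is anisotropic, is not retract rational either.

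We work in characteristic zero. The field $K$ may contain any given algebraically closed field, but such constants are not needed: Corollary \ref{explicit} gives an explicit example over the field of rational functions in seven variables over $\mathbb{Q}$.

The proof first passes from $G$ to the adjoint group of its anisotropic kernel. Elements of the latter have multipliers in $K^*/K^{*2}$, and the multiplier of an $R$-trivial element is a product of norms from fields over which the kernel becomes sufficiently isotropic. Following the method of \cite{Pl}, \cite{Me1} and \cite{Gi1}, we control these norms over iterated Laurent series fields. The main point is to find kernels which occur inside $E_8$ and for which all these norms come from large subfields of one triquadratic extension. We then separate a multiplier from such norms by means of polynomial functions on the Galois group.

\section{$R$-equivalence and the Rost invariant} \label{prelim}

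All fields in this paper have characteristic zero. Let $G$ be a connected reductive group over a field $K$. Recall that $G(K)$ is Zariski dense in $G$. We denote by $\OO \subseteq K(y)$ the ring of rational functions that are regular at $0$ and at $1$.

\begin{defn}
  An element of $G(K)$ is \emph{$R$-trivial} if it equals $g(1)$ for some $g \in G(\OO)$ with $g(0)=1$.
\end{defn}

These elements form a normal subgroup of $G(K)$, and the quotient is denoted by $G(K)/R$. It is functorial in $G$ and in $K$. A variety is \emph{retract rational} if the identity of some dense open subset factors through an open subset of an affine space. Stably rational varieties have this property, and it is preserved by field extensions.

\begin{lemma} \label{retract}
  (i) If $G$ is retract rational, then $G(K)/R$ is trivial.

  (ii) If $K'/K$ is purely transcendental, then $G(K)/R \to G(K')/R$ is injective.
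\end{lemma}
\begin{proof}
  (i) Lines in affine space show that $G$ has a dense open subset $V$ in which any two $K$-points are the values at $0$ and $1$ of a point of $V(\OO)$. Given $g \in G(K)$, choose $h \in V(K)$ with $gh \in V(K)$, join $h$ to $gh$, and multiply by $h^{-1}$.

  (ii) Specialise the transcendental variables to general values in $K$.
\end{proof}

We put $\cohom^n(K) := \cohom^n(K,\integers/2)$, and write $(a) \in \cohom^1(K)$ for the class of $a \in K^*$. A \emph{symbol} is a cup product $(a_1)\cdots(a_n)$; in particular, zero is a symbol. We identify $\cohom^2(K)$ with the $2$-torsion in the Brauer group, and $\cohom^3(K)$ with the $2$-torsion in $\cohom^3(K,\mathbb{Q}/\integers(2))$.

Every simply connected, absolutely almost simple group $H$ has a Rost invariant
\[
  r = r_H: \cohom^1(K,H) \longto \cohom^3(K,\mathbb{Q}/\integers(2)),
\]
which commutes with field extensions. We denote its $2$-primary component by $r_2$. The following properties can be found in \cite{GMS} and \cite[\S 31, \S 40]{KMRT}; for the second one, see \cite[Lemme 7]{Gi2}.
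\begin{itemize}
 \item[(R1)] The Rost invariant is compatible with homomorphisms of simply laced groups that send coroots to coroots, and with the inclusion $F_4 \subseteq E_6$.
 \item[(R2)] Let $H'$ be the twist of $H$ by a cocycle $\eta$ with values in $H$. Then $r_H(\zeta\eta) = r_{H'}(\zeta) + r_H(\eta)$ for every cocycle $\zeta$ with values in $H'$.
 \item[(R3)] Let $A$ be a central simple algebra of exponent $2$. On $\cohom^1(K,\SL_1(A)) = K^*/\Nrd(A^*)$, the Rost invariant is $t \mapsto (t)[A]$.
 \item[(R4)] For split spin groups, $r$ is the Arason invariant of the associated quadratic form. For the split group $F_4$, the values of $r_2$ are symbols.
\end{itemize}

\section{Reduction to the anisotropic kernel}

We number Dynkin diagrams as Bourbaki does. Deleting the vertex $1$ or the vertex $8$ defines a Levi subgroup of the split group $E_8$. Its centre is $\Gm$, because $E_8$ is adjoint. Its derived group $H_0$ is the split simply connected group $\Spin_{14}$ or $E_7$, respectively.

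\begin{prop} \label{kernel}
  Let $H$ and $G$ be the twists of $H_0$ and of $E_8$ by a class $\xi \in \cohom^1(K,H_0)$, and suppose that $H$ is anisotropic. Then $G$ has $K$-rank one and anisotropic kernel $H$, and there is a surjective homomorphism
  \[
    W(K,G) \longto H^{\ad}(K)/R .
  \]
\end{prop}
\begin{proof}
  By construction, $G$ has opposite maximal parabolic subgroups $LU$ and $LU^-$, where the Levi subgroup $L$ has centre $\Gm$ and derived group $H$. They are minimal because $H$ is anisotropic. This proves the first claim.

  The big cell $\Omega = U^- L U \cong U^- \times L \times U$ is open in $G$. By density, every element of $G(K)$ is a product of two elements of $\Omega(K)$. Hence $L(K) \to W(K,G)$ is surjective. The map $L(K) \to H^{\ad}(K) = (L/\Gm)(K)$ is surjective by Hilbert's Theorem 90. So it suffices to prove that every $l \in L(K) \cap G(K)^+$ is $R$-trivial in $L$.

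  Unipotent radicals are affine spaces, so $l$ is $R$-trivial in $G$. Choose $g \in G(\OO)$ with $g(0) = 1$ and $g(1) = l$. Both closed points of $\mathrm{Spec}(\OO)$ are sent to $\Omega$, and therefore $g \in \Omega(\OO)$. Its component in $L(\OO)$ joins $1$ to $l$.
\end{proof}

We first consider kernels of type $D_7$. Let $q$ be a quadratic form of dimension $14$ whose Witt class lies in the third power $I^3(K)$ of the fundamental ideal. Then $q$ comes from a class in $\cohom^1(K,\Spin_{14})$, and we have $H = \Spin(q)$ and $H^{\ad} = \PGO^+(q)$. Put
\[
  \Sim(q) := \{\lambda \in K^* \mid \lambda q \cong q\},
\]
and let $\Hyp(q) \subseteq K^*$ be generated by the groups $N_{E/K}(E^*)$ for all finite extensions $E/K$ over which $q$ is hyperbolic. According to Merkurjev \cite[Theorem 1]{Me1}, the multiplier of similitudes induces an isomorphism
\begin{equation} \label{merkurjev}
  \PGO^+(q)(K)/R \;\cong\; \Sim(q)/K^{*2}\Hyp(q).
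\end{equation}

For kernels of type $E_7$, we need a partial substitute for \eqref{merkurjev}. In the rest of this section, $H$ denotes the twist of the split simply connected group $E_7$ by a class $\xi \in \cohom^1(K,E_7)$. Its centre is $\mu_2$, so we have a connecting homomorphism
\[
  \delta: H^{\ad}(K) \longto \cohom^1(K,\mu_2) = K^*/K^{*2}.
\]

\begin{lemma} \label{isotropy}
  (i) If some cocharacter $\Gm \to H^{\ad}$ over $K$ does not lift to $H$, then $r_2(\xi)$ is a symbol.

  (ii) If $H$ is isotropic, then $r_2(\xi)$ is a sum of two symbols.
\end{lemma}
\begin{proof}
  By \cite{Ti2}, the set of distinguished vertices in the index of an isotropic, non-split group of type $E_7$ is one of
  \[
    \{1\}, \quad \{6\}, \quad \{7\}, \quad \{1,6\}, \quad \{1,6,7\}, \quad \{1,3,4,6\}.
  \]
  If a vertex is distinguished, then $\xi$ comes from the corresponding maximal parabolic subgroup of $E_7$, and hence from its Levi subgroup. It even comes from the derived group of the latter, since the quotient is $\Gm$.

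  (i) The fundamental coweights with numbers $1,3,4,6$ lie in the coroot lattice. So the dominant coweight conjugate to the given cocharacter involves one of the vertices $2,5,7$, and that vertex is distinguished. The list shows that $7$ is distinguished. Thus $\xi$ comes from the split simply connected group $E_6$.

  The map $\cohom^1(K,F_4 \times \mu_3) \to \cohom^1(K,E_6)$ is surjective \cite[\S 3]{Ga}. Hence there is a class $\xi' \in \cohom^1(K,F_4)$ whose image agrees with $\xi$ over an extension of degree $1$ or $3$. Restriction to such an extension is injective on $2$-primary components. So $r_2(\xi) = r_2(\xi')$ by (R1), and this is a symbol by (R4).

  (ii) We have just treated the case where $7$ is distinguished. Otherwise $1$ or $6$ is distinguished, and $\xi$ comes from $\Spin_{12}$ or from $\Spin_{10} \times \SL_2$. As $\cohom^1(K,\SL_2)$ is trivial, $r(\xi)$ is then the Arason invariant of a form of dimension at most $12$ in $I^3(K)$. By Pfister \cite[Satz 14 and Zusatz]{Pf}, such a form is Witt equivalent to $\langle 1,-a\rangle \otimes \varphi$ for some $6$-dimensional form $\varphi$ in $I^2(K)$. The Clifford invariant of $\varphi$ is a sum of two symbols, and the claim follows.
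\end{proof}

The next proof adapts the residue argument behind \eqref{merkurjev}.

\begin{prop} \label{E7norms}
  Let $h \in H^{\ad}(K)$ be $R$-trivial. Then $\delta(h)$ is represented by a product of norms from finite extensions $E/K$ over which $r_2(\xi)$ becomes a symbol.
\end{prop}
\begin{proof}
  Choose $g \in H^{\ad}(\OO)$ with $g(0)=1$ and $g(1)=h$. The class $\delta(g) \in \cohom^1(\OO,\mu_2) = \OO^*/\OO^{*2}$ is represented by $c\,p_1 \cdots p_s$, where $c \in K^*$, and the $p_j \in K[y]$ are distinct monic irreducible polynomials that vanish neither at $0$ nor at $1$. Since $\delta(g(0))$ is trivial, $\delta(h)$ is the class of $\prod_j p_j(1)/p_j(0)$. The $j$-th factor is a norm from $E := K[y]/(p_j)$, so it suffices to show that $r_2(\xi)$ becomes a symbol over $E$.

  The completion of $K(y)$ at $p_j$ is $E((z))$, and $\delta(g)$ has odd valuation there. The Cartan decomposition for reductive groups over complete discrete valuation rings (see \cite{BT} or \cite{AHH}) allows us to write
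  \[
    g = g_1\, \nu(z)\, g_2
  \]
  with $g_1, g_2 \in H^{\ad}(E[[z]])$ and a cocharacter $\nu$ of $H^{\ad}$ over $E$. The classes $\delta(g_1)$ and $\delta(g_2)$ are represented by units. Hence $\delta(\nu(z))$ is nontrivial, and $\nu$ does not lift to $H$. Now apply Lemma \ref{isotropy}(i) over $E$.
\end{proof}

\begin{lemma} \label{E7construction}
  Suppose that $K$ contains an algebraically closed field $k$. Let $A$ be a non-split tensor product of three quaternion algebras over $K$, and let $t \in K^*$. Then there is a class $\xi \in \cohom^1(K,E_7)$ with the following properties:
  \begin{itemize}
   \item[(i)] $r(\xi) = (t)[A]$.
   \item[(ii)] The image of $\delta$ contains the class of every $\lambda \in K^*$ with $\lambda^2 \in \Nrd(A^*)$.
  \end{itemize}
\end{lemma}
\begin{proof}
  The subsystem $A_7$ of $E_7$ defines a homomorphism $\iota: \SL_8 \to E_7$ that sends coroots to coroots. The $56$-dimensional representation restricts to $\Lambda^2 \oplus \Lambda^6$. So $\iota$ has kernel $\mu_2$, and it maps $\mu_4$ onto the centre of $E_7$. The tensor product $\SL_2^3 \to \SL_8$ therefore induces a homomorphism
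  \[
    \PGL_2^3 \longto \SL_8/\mu_2 \subseteq E_7 .
  \]
  Let $\eta$ be the image of a cocycle that describes the three quaternion algebras.

  We claim that $r(\eta) = 0$. For a split semisimple group over an algebraically closed field, Merkurjev \cite{Me2} identifies the group of normalised cohomological invariants with values in $\cohom^3(-,\mathbb{Q}/\integers(2))$ with a quotient $Q/\mathrm{Dec}$. Here $Q$ consists of the Weyl-invariant elements in the symmetric square of the character lattice, and $\mathrm{Dec}$ is generated by the second Chern classes of representations. For $\PGL_2^3$, the group $Q$ is generated by the squares of the three simple roots. Up to sign, these are the second Chern classes of the adjoint representations of the three factors. So all these invariants vanish over $k$, which proves the claim.

  Let $\zeta$ be a cocycle with values in $\mu_8$ that represents $t \in K^*/K^{*8}$, and put $\xi := \iota(\zeta)\eta$. The twist of $\SL_8$ by $\eta$ is $\SL_1(A)$. Hence (i) follows from (R1), (R2) and (R3).

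  Since $\zeta$ is central, the twist of $\SL_8$ by $\xi$ is again $\SL_1(A)$. Thus we obtain $\iota: \SL_1(A) \to H$. Suppose that $\lambda^2 = \Nrd(m)$, and choose $\rho \in \overline{K}$ with $\rho^4 = \lambda$. Then $s := m/\rho$ lies in $\SL_1(A)(\overline{K})$, and every Galois automorphism $\sigma$ satisfies
  \[
    s^{-1}\sigma(s) = \rho/\sigma(\rho) \in \mu_4 .
  \]
  So $\iota(s)$ defines a $K$-point of $H^{\ad}$. Its image under $\delta$ is given by the cocycle $\sigma \mapsto \rho^2/\sigma(\rho^2)$, which represents $\lambda$.
\end{proof}

\section{An auxiliary result on norms}

We begin with a well-known property of biquadratic extensions.

\begin{lemma} \label{biquadratic}
  Let $a,b,u \in K^*$ satisfy $(a)(u) = (b)(u) = 0$. Then $u$ is the product of a square and a norm from $K(\sqrt{a},\sqrt{b})$.
\end{lemma}
\begin{proof}
  By assumption, $u$ is the norm of some $y \in K(\sqrt{a})$ and of some $z \in K(\sqrt{b})$. We may assume that the compositum has degree $4$. If $y+z = 0$, then $y \in K$ and $u = y^2$. Otherwise $y+z$ has the nonzero norm $u\,(\Tr(y) + \Tr(z))^2$.
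\end{proof}

Let $\Gamma := \FF_2^3$, with basis $\sigma_1,\sigma_2,\sigma_3$ and coordinate functions $x_1,x_2,x_3$. We denote by $C_d$ the space of functions $\Gamma \to \FF_2$ given by polynomials of degree at most $d$. The group $\Gamma$ acts on
\[
  \FF_2 = C_0 \subseteq C_1 \subseteq C_2 \subseteq C_3
\]
by translations. For every $\sigma \in \Gamma$, the operator $f \mapsto \sigma f + f$ lowers the degree.

\begin{lemma} \label{coboundary}
  Let $d \in \{1,2\}$, and let $\Delta \subseteq \Gamma$ be a subgroup. Then the natural map $\cohom^1(\Delta,C_{d-1}) \to \cohom^1(\Delta,C_d)$ is zero.
\end{lemma}
\begin{proof}
  A cocycle with values in $C_0$ is a homomorphism $\Delta \to \FF_2$. It is the coboundary of any linear function on $\Gamma$ that extends it.

  Now let $d = 2$ and $\Delta \neq 0$. The space $C_3$ of all functions is a free $\FF_2[\Delta]$-module. So every cocycle with values in $C_1$ has the form $\sigma \mapsto \sigma f + f$ for some $f \in C_3$. After a change of basis, we may assume $\sigma_1 \in \Delta$. If $f$ involved the monomial $x_1x_2x_3$, then $\sigma_1 f + f$ would involve $x_2x_3$. Hence $f \in C_2$.
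\end{proof}

The case $d=2$ of the following proposition says in particular that Lemma \ref{biquadratic} does not extend to three square roots. That phenomenon is known from the work of Shapiro, Tignol and Wadsworth \cite{STW}, and it underlies \cite{Gi1}. We treat both cases together, using the divisor sequence of a torus in the manner of \cite{CTS}.

\begin{prop} \label{norms}
  Let $k$ be an algebraically closed field, let $n \geq 1$, and let $d \in \{1,2\}$. Then there are a finitely generated extension $K_0/k$, an extension
  \[
    M = K_0(\sqrt{a_1},\sqrt{a_2},\sqrt{a_3})
  \]
  of degree $8$, elements $\lambda_1,\dots,\lambda_n \in K_0^*$ and a homomorphism $\psi: K_0^* \to \FF_2^n$ with the following properties:
  \begin{itemize}
   \item[(i)] The $\psi(\lambda_j)$ form a basis of $\FF_2^n$.
   \item[(ii)] $\psi$ vanishes on all norms from subfields of $M$ of degree $2^{d+1}$ over $K_0$.
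   \item[(iii)] If $d=2$, then each $\lambda_j$ is a norm from each $K_0(\sqrt{a_i})$. If $d=1$, then each $\lambda_j^2$ is a norm from $M$.
  \end{itemize}
\end{prop}
\begin{proof}
  We first define a $\Gamma$-lattice $\Lambda$, an invariant element $e \in \Lambda$, and an equivariant homomorphism $\phi: \Lambda \to C_{d-1}$ with $\phi(e) = 1$.
  \begin{itemize}
   \item For $d=2$, let $\Lambda$ have the basis $e,\ell_1,\ell_2,\ell_3$, with $\sigma_i \ell_i = e - \ell_i$ and $\sigma_i \ell_j = \ell_j$ for $j \neq i$. Put $\phi(\ell_i) := x_i$.
   \item For $d=1$, let $\Lambda$ be generated by $e$ and by elements $m_\gamma$ for $\gamma \in \Gamma$, which $\Gamma$ permutes by translation, subject to the single relation $\sum_\gamma m_\gamma = 2e$. Put $\phi(m_\gamma) := 0$.
  \end{itemize}

  Let $a_1,a_2,a_3$ be independent variables over $k$. The group $\Gamma$ acts on the field $M_0 := k(\sqrt{a_1},\sqrt{a_2},\sqrt{a_3})$, with $\sigma_i$ changing the sign of $\sqrt{a_i}$ only. Let $M$ be the fraction field of the group algebra $M_0[\Lambda^n]$, and put $K_0 := M^\Gamma$. Let $\lambda_j \in K_0^*$ be the monomial given by $e$ in the $j$-th copy of $\Lambda$. The monomials given by $\ell_i$ and by $m_0$ show that (iii) holds.

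  The ring $M_0[\Lambda^n]$ is factorial. So we have an exact sequence of $\Gamma$-modules
  \[
    1 \longto M_0^* \times \Lambda^n \longto M^* \longto D \longto 0,
  \]
  where $\Gamma$ permutes a basis of the divisor group $D$. Thus $D$ is a direct sum of modules $\integers[\Gamma/\Delta]$, and $\Ext^1_\Gamma(D,-)$ is the corresponding product of functors $\cohom^1(\Delta,-)$. By Lemma \ref{coboundary}, the map
  \begin{equation} \label{ext}
    \Ext^1_\Gamma(D,C_{d-1}^n) \longto \Ext^1_\Gamma(D,C_d^n)
  \end{equation}
  is zero. Consider the homomorphism $M_0^* \times \Lambda^n \to C_{d-1}^n$ that is trivial on $M_0^*$ and equal to $\phi$ on each copy of $\Lambda$. The obstruction to extending it to an equivariant homomorphism
  \[
    \Psi: M^* \longto C_d^n
  \]
  lies in the image of \eqref{ext}. Hence such an extension exists. Invariant functions on $\Gamma$ are constant, so $\Psi$ restricts to a homomorphism $\psi: K_0^* \to \FF_2^n$. It satisfies (i).

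  Finally, let $\Delta \subseteq \Gamma$ have index $2^{d+1}$, and let $\gamma_0,\dots,\gamma_d$ be a basis of a complement. For every nonzero $b \in M^\Delta$, we have
  \[
    \psi\big(N_{M^\Delta/K_0}(b)\big) = (1+\gamma_0)\cdots(1+\gamma_d)\,\Psi(b).
  \]
  This vanishes, because each of the $d+1$ operators lowers the degree.
\end{proof}

\section{Nontriviality of the Whitehead group}

We prove the main theorem after some lemmas on valued fields. Fix data as in Proposition \ref{norms}. We call a finite extension of $K_0$ \emph{admissible} if it contains a subfield of $M$ of degree $2^{d+1}$ over $K_0$. By transitivity of the norm, $\psi$ vanishes on all norms from admissible extensions. Note that $-1$ is a square in $K_0$.

Let $\Khat$ be an iterated Laurent series field over $K_0$ in $m$ variables $t_i$. It is henselian for a valuation $v$ with value group $\integers^m$. The group $\Khat^*$ is the direct product of $K_0^*$, the group of monomials in the $t_i$, and the divisible group of $1$-units. We extend $\psi$ to $\Khat^*$ by letting it vanish on the last two factors.

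Given a finite extension $E/\Khat$, we extend $v$ to $E$. We identify its residue field $E_0$ with the algebraic closure of $K_0$ in $E$. Elements of $E^*$ will be called \emph{independent} if their values are linearly independent in $v(E^*)/2v(E^*)$.

\begin{lemma} \label{ramification}
  Let $E/\Khat$ be a finite extension such that $\psi \circ N_{E/\Khat}$ is nonzero. Then one of the following holds:
  \begin{itemize}
   \item[(a)] The $t_i$ are independent in $E$, and $E_0$ is not admissible.
   \item[(b)] There is exactly one nontrivial squarefree monomial $\tau$ with $v(\tau) \in 2v(E^*)$, and $\tau \in uE^{*2}$ for some $u \in E_0^*$ with $\psi(N_{E_0/K_0}(u)) \neq 0$.
  \end{itemize}
\end{lemma}
\begin{proof}
  Choose a basis $\tau_1,\dots,\tau_m$ of the group of monomials and integers $e_j \geq 1$ such that the $v(\tau_j)/e_j$ form a basis of $v(E^*)$. Since $1$-units are divisible, we can write $\tau_j = u_j \pi_j^{e_j}$ with $u_j \in E_0^*$ and $\pi_j \in E^*$. Modulo squares, $E^*$ is generated by $E_0^*$ and the $\pi_j$.

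  As the residue characteristic is zero, $E$ has degree $e := e_1 \cdots e_m$ over $E' := E_0 \otimes_{K_0} \Khat$. Hence
  \[
    N_{E/E'}(c) = c^e \quad\text{for } c \in E_0^*, \qquad N_{E/E'}(\pi_j) = \pm(\tau_j/u_j)^{e/e_j}.
  \]
  If two of the $e_j$ were even, then all these norms would be squares, contrary to our assumption. If all $e_j$ are odd, then the $t_i$ are independent, and the image of $\psi \circ N_{E/\Khat}$ is $\psi(N_{E_0/K_0}(E_0^*))$; this gives (a). If only $e_1$ is even, then that image is generated by $\psi(N_{E_0/K_0}(u_1))$; this gives (b), with $\tau$ the squarefree part of $\tau_1$.
\end{proof}

For a subset $I \subseteq \{1,2,3\}$, we put $a_I := \prod_{i \in I} a_i$ and $t_I := \prod_{i \in I} t_i$. Consider the $14$-dimensional quadratic form
\begin{equation} \label{form}
  q := \mathop{\perp}_{I \neq \emptyset} \; t_I \langle 1, -a_I \rangle .
\end{equation}
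It lies in $I^3$, since its Witt class is the difference
\[
  \bigotimes_{i=1}^3 \langle 1,t_i \rangle - \bigotimes_{i=1}^3 \langle 1, a_it_i \rangle
\]
of two Pfister forms.

We will use Springer's theorem in the following form; see \cite[Chapter VI]{Lam} and \cite{Wa}. Let $f_1,\dots,f_s \in E^*$ have distinct values modulo $2v(E^*)$, and let $q_1,\dots,q_s$ be forms over $E_0$. Then $f_1q_1 \perp \dots \perp f_sq_s$ is hyperbolic (respectively, anisotropic) if and only if every $q_j$ is.

\begin{lemma} \label{D7lemma}
  Let $d=2$ and $\Khat = K_0((t_1))((t_2))((t_3))$. Then the form $q$ in \eqref{form} is anisotropic over $\Khat$, and $\psi$ vanishes on all norms from finite extensions $E/\Khat$ over which $q$ is hyperbolic.
\end{lemma}
\begin{proof}
  None of the seven $a_I$ is a square in $K_0$, so $q$ is anisotropic. Suppose that $q$ is hyperbolic over $E$. We exclude both cases of Lemma \ref{ramification}.

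  In case (a), all $\langle 1,-a_I \rangle$ are hyperbolic over $E_0$. Thus $E_0$ contains $M$, a contradiction.

  In case (b), we may assume $\tau = t_1$, because $q$ is unchanged if we apply the same element of $\mathrm{GL}_3(\FF_2)$ to the square classes of the $t_i$ and to those of the $a_i$. Then $1,t_2,t_3,t_2t_3$ have distinct values modulo $2v(E^*)$. The residue forms belonging to $1$, $t_2$ and $t_3$ are
  \[
    u\langle 1,-a_1 \rangle \qquad\text{and}\qquad \langle 1,-a_i \rangle \perp u \langle 1,-a_1a_i \rangle \quad\text{for } i = 2,3.
  \]
  They are hyperbolic. So $a_1$ is a square in $E_0$, and $(a_2)(u) = (a_3)(u) = 0$ over $E_0$. By Lemma \ref{biquadratic}, $u$ is, up to a square, a norm from the admissible field $E_0(\sqrt{a_2},\sqrt{a_3})$. This contradicts $\psi(N_{E_0/K_0}(u)) \neq 0$.
\end{proof}

For type $E_7$, we use residues in cohomology instead. Let $E/\Khat$ be finite, and let $f_1,\dots,f_m \in E^*$ be independent. Since $-1$ is a square, $\cohom^*(E)$ is the exterior algebra over $\cohom^*(E_0)$ on the classes $(f_j)$; see \cite{Wa}. So every homomorphism $\chi: v(E^*) \to \FF_2$ defines an $\cohom^*(E_0)$-linear derivation $\partial_\chi$ of $\cohom^*(E)$, with $\partial_\chi (f) = \chi(v(f))$ for all $f \in E^*$. We call the classes $\partial_\chi s$ the \emph{residues} of $s \in \cohom^*(E)$.

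\begin{lemma} \label{symbols}
  Let $s \in \cohom^p(E)$ be a symbol, with $p \geq 2$.
  \begin{itemize}
   \item[(i)] Every residue of $s$ is a symbol.
   \item[(ii)] If all residues of $s$ lie in $\cohom^{p-1}(E_0)$, then $s = (f)s_0$ for some $f \in E^*$ and $s_0 \in \cohom^{p-1}(E_0)$. In particular, the residues of $s$ form a group of order at most $2$.
  \end{itemize}
\end{lemma}
\begin{proof}
  We may assume $s = (f_1)\cdots(f_p) \neq 0$. The product is alternating, so we are free to replace the $f_j$ by another basis of their span in $E^*/E^{*2}$.

  (i) Arrange $\chi(v(f_j)) = 0$ for $j \geq 2$. Then $\partial_\chi s$ is zero or $(f_2)\cdots(f_p)$.

  (ii) Arrange that $f_1,\dots,f_l$ are independent, and that the other $f_j$ lie in $E_0^*$. If $l \geq 2$, then $(f_2)\cdots(f_p)$ is a residue outside $\cohom^{p-1}(E_0)$. Hence $l \leq 1$.
\end{proof}

\begin{lemma} \label{E7lemma}
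  Let $d=1$ and $\Khat = K_0((t_1))((t_2))((t_3))((t_0))$, and put
  \[
    \alpha := (a_1)(t_1) + (a_2)(t_2) + (a_3)(t_3).
  \]
  Then $(t_0)\alpha$ is not a sum of two symbols over $\Khat$, and $\psi$ vanishes on all norms from finite extensions $E/\Khat$ over which $(t_0)\alpha$ is a symbol.
\end{lemma}
\begin{proof}
  For a Brauer class $\beta$ and a nonsquare $a$ over any field $F$, the index of $\beta + (a)(t)$ over $F((t))$ is twice the index of $\beta$ over $F(\sqrt{a})$. Applying this three times, we see that $\alpha$ has index $8$, so it is not a sum of two symbols. As $\alpha$ is a residue of $(t_0)\alpha$, the first claim follows from Lemma \ref{symbols}(i).

  Suppose that $(t_0)\alpha$ is a symbol over $E$. Again we exclude both cases of Lemma \ref{ramification}. Let $S \cong \FF_2^3$ be the subgroup of $K_0^*/K_0^{*2}$ generated by the $a_i$.

  In case (a), the residue $\alpha$ is a symbol over $E$. Its own residues are the classes $(a)$ with $a \in S$. By Lemma \ref{symbols}(ii), a subgroup of order $4$ in $S$ becomes trivial in $E_0^*/E_0^{*2}$. Thus $E_0$ is admissible, a contradiction.

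  Now consider case (b) with $\tau = t_0$. Then $t_1,t_2,t_3$ are independent, and $(u)\alpha$ is a symbol. Its residues are the classes $(u)(a)$ with $a \in S$. By Lemma \ref{symbols}(ii), they vanish on a subgroup of order $4$, say generated by $a$ and $b$. By Lemma \ref{biquadratic}, $u$ is, up to a square, a norm from the admissible field $E_0(\sqrt{a},\sqrt{b})$. This contradicts $\psi(N_{E_0/K_0}(u)) \neq 0$.

  There remains case (b) with $\tau \neq t_0$. The class $\alpha$ is unchanged if we apply an element of $\mathrm{GL}_3(\FF_2)$ to the square classes of $t_1,t_2,t_3$ and its inverse transpose to those of $a_1,a_2,a_3$. So we may assume that $\tau$ is $t_1$ or $t_0t_1$. In both situations, $t_0,t_2,t_3$ are independent, and $(t_0)(t_1) = (t_0)(u)$ over $E$. Hence $(t_0)\alpha = (t_0)\beta$ with
  \[
    \beta := (a_1)(u) + (a_2)(t_2) + (a_3)(t_3),
  \]
  and the residue $\beta$ is a symbol. Lemma \ref{symbols}(ii) shows that one of $a_2$, $a_3$, $a_2a_3$ is a square in $E_0$. After a further change of basis in the indices $2$ and $3$, we may assume that $a_3$ is.

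  The element $a_2$ is not a square in $E_0$, since $E_0$ would otherwise be admissible. Write $\beta = (f)s_0$ as in Lemma \ref{symbols}(ii). Comparing residues, we find $s_0 = (a_2)$ and $f \in ct_2E^{*2}$ for some $c \in E_0^*$. Therefore
  \[
    (a_1)(u) = (a_2)(c) \qquad\text{in } \cohom^2(E_0).
  \]
  By the common slot theorem \cite[Chapter III, 4.13]{Lam}, there is an element $w \in E_0^*$ with $(a_1)(u) = (a_1)(w) = (a_2)(w)$. Then $u/w$ is a norm from $E_0(\sqrt{a_1})$, and $w$ is a norm from $E_0(\sqrt{a_1a_2})$. Both fields contain $\sqrt{a_3}$, so they are admissible. This again contradicts $\psi(N_{E_0/K_0}(u)) \neq 0$.
\end{proof}

\begin{thm} \label{main}
  Let $k$ be an algebraically closed field of characteristic zero, and let $n \geq 1$. For each of the two Tits indices $E_{8,1}^{91}$ and $E_{8,1}^{133}$, there are a finitely generated extension $K/k$ and a group $G$ over $K$ with this index such that both $W(K,G)$ and $G(K)/R$ have $(\integers/2)^n$ as a quotient.
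\end{thm}
\begin{proof}
  The surjection in Proposition \ref{kernel} factors through $G(K)/R$, because its proof shows that elements of $L(K)$ which are $R$-trivial in $G$ are $R$-trivial in $L$. So it suffices to find anisotropic twists $H$ of $\Spin_{14}$ and of $E_7$, as in that proposition, for which $H^{\ad}(K)/R$ maps onto $\FF_2^n$.

  For $E_{8,1}^{91}$, we apply Proposition \ref{norms} with $d=2$, and put
  \[
    K := K_0(t_1,t_2,t_3) \subseteq \Khat .
  \]
  Let $q$ be the form \eqref{form} over $K$. It is anisotropic by Lemma \ref{D7lemma}, and hence so is $H := \Spin(q)$. If $q$ is hyperbolic over a finite extension $E/K$, then it is hyperbolic over each field factor of $E \otimes_K \Khat$. Norms from $E$ are products of norms from these factors. So $\psi$ vanishes on $K^{*2}\Hyp(q)$ by the same lemma.

  On the other hand, $(a_i)(\lambda_j) = 0$ for all $i$, and hence $(a_I)(\lambda_j) = 0$ for all $I$. Thus $\lambda_j$ is a similarity factor of each summand in \eqref{form}, and $\lambda_j \in \Sim(q)$. In view of \eqref{merkurjev}, $\psi$ induces the required surjection $\PGO^+(q)(K)/R \to \FF_2^n$.

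  For $E_{8,1}^{133}$, we apply Proposition \ref{norms} with $d=1$, and put
  \[
    K := K_0(t_0,t_1,t_2,t_3) \subseteq \Khat .
  \]
  Let $A$ be the tensor product of the quaternion algebras $(a_i,t_i)$ for $i=1,2,3$, so that $[A] = \alpha$. Let $\xi$ be given by Lemma \ref{E7construction} for $t = t_0$, and let $H$ be the twist of $E_7$ by $\xi$. Then $r(\xi) = (t_0)\alpha$. Lemma \ref{E7lemma} and Lemma \ref{isotropy}(ii) show that $H$ is anisotropic.

  Passing to $\Khat$ as before, we deduce from Proposition \ref{E7norms} and Lemma \ref{E7lemma} that
  \[
    \psi \circ \delta: H^{\ad}(K) \longto \FF_2^n
  \]
  vanishes on all $R$-trivial elements. The algebra $A$ contains $M \otimes_{K_0} K$ as a maximal subfield, so each $\lambda_j^2$ is a reduced norm from $A$. By Lemma \ref{E7construction}(ii), each $\lambda_j$ lies in the image of $\delta$. Hence $\psi \circ \delta$ is surjective.
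\end{proof}

\begin{cor} \label{explicit}
  Let $K = k(\lambda,u_1,u_2,u_3,t_1,t_2,t_3)$ be a rational function field in seven variables over any field $k$ of characteristic zero, and put $a_i := u_i^2 - \lambda$. Let $q$ be the form \eqref{form}. Then $\Spin(q)$ is the anisotropic kernel of a group $G$ of type $E_8$ over $K$ with $W(K,G) \neq 1$.
\end{cor}
\begin{proof}
  Apply Proposition \ref{norms} over $\overline{k}$ with $d=2$ and $n=1$, writing $b_i$ for the elements called $a_i$ there. The monomial $\ell_i$ has the form $u_i + w_i\sqrt{b_i}$ with $u_i \in K_0$ and $w_i \in K_0^*$. So $\lambda := \lambda_1$ satisfies
  \[
    u_i^2 - \lambda = b_iw_i^2 .
  \]
  The field $M$ has transcendence degree $7$ over $\overline{k}$, and it is algebraic over the subfield generated by $\lambda$, the $u_i$ and the $w_i$. These seven elements are therefore algebraically independent.

  Thus $K$ embeds into the field in the first part of the proof of Theorem \ref{main}, in such a way that $q$ becomes isometric to the form used there. It follows that $q$ is anisotropic, and that $\lambda \notin K^{*2}\Hyp(q)$. But $\lambda = u_i^2 - a_i$ is a norm from each $K(\sqrt{a_i})$, so $\lambda \in \Sim(q)$. Now apply \eqref{merkurjev} and Proposition \ref{kernel}.
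\end{proof}

Let $k$ again be algebraically closed. Choose a representation of the split group $E_8$ over $k$ with a dense open subset $V$ that is an $E_8$-torsor over a variety $B$. Twisting $E_8$ by the generic fibre of $V \to B$ gives a \emph{generic group} $G_{\gen}$ of type $E_8$ over $k(B)$.

\begin{cor}
  The groups in Theorem \ref{main} are not retract rational. The group $G_{\gen}$ is anisotropic, and it is not retract rational either.
\end{cor}
\begin{proof}
  The first claim follows from Lemma \ref{retract}(i). Let $G$ be one of these groups, obtained from $\xi \in \cohom^1(K,E_8)$. The twist of $V$ by $\xi$ is open in an affine space, so its function field $K'$ is purely transcendental over $K$. This twist dominates $B$, and $V \to B$ pulls back to the constant torsor $\xi$ on it. Hence $G_{\gen}$ and $G$ become isomorphic over $K'$. By Lemma \ref{retract}, $G_{\gen}$ is not retract rational.

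  Purely transcendental extensions do not change the Tits index. So a vertex that is distinguished for $G_{\gen}$ is distinguished for both groups in Theorem \ref{main}. As their sets of distinguished vertices are $\{1\}$ and $\{8\}$, there is no such vertex.
\end{proof}

\begin{rem}
  The proof of Theorem \ref{main} also provides adjoint groups of types $D_7$ and $E_7$ with trivial Tits algebras that are not retract rational. The dimension $14$ in \eqref{form} is the smallest possible: forms of dimension at most $12$ in $I^3(K)$ satisfy $\Sim(q) = K^{*2}\Hyp(q)$, by \cite{PTW} and the classical case of Pfister forms.
\end{rem}

\begin{rem}
  In Proposition \ref{norms}, one can take the direct sum of countably many copies of $\Lambda$. Then $K_0$ is no longer finitely generated over $k$, and $\psi$ takes values in a countable product of copies of $\FF_2$, where the $\psi(\lambda_j)$ are linearly independent. The proofs are otherwise unchanged. They show that $W(K,G)$ can be infinite for both indices of rank one.
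\end{rem}

\end{document}
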